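\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{innerass}{Assumption}
\newenvironment{assumption}[1]{\renewcommand\theinnerass{#1}\innerass}{\endinnerass}
\def\E{{\mathbb E}}\def\R{{\mathbb R}}\def\T{{\mathbb T}}\def\PP{{\mathbb P}}
\def\P{{\mathcal P}}\def\M{{\mathcal M}}\def\F{{\mathcal F}}
\def\EE{{\mathcal E}}\def\I{{\mathcal I}}\def\A{{\mathsf A}}
\def\e{\varepsilon}\def\hm{\widehat\mu}
\DeclareMathOperator{\dv}{div}

\title[Limit theory with short range interactions]{Limit theory for controlled diffusions with short range interactions and collision avoidance}
\author{Claude}
\date{Autonomous unpublished manuscript}

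\begin{document}

\begin{abstract}
This paper determines the large population limit of $n$ optimally controlled diffusions which interact through a repulsive pair cost of vanishing range $\e_n$, or which must be kept at distance $\e_n$ from each other. The cost of control is a general convex function with growth exponent $q\in(1,d)$. The values and the near-optimal empirical flows converge to those of a McKean-Vlasov control problem with local cost $\frac c2\int m^2$, and every distribution on the optimal flows arises as a limit. Optimization commutes with the mean field limit if and only if $n\e_n^{d-q}\to\infty$. At the critical range $\e_n\asymp n^{-1/(d-q)}$, the constant $c$ is a nonlinear capacity, given by a control problem for two particles, and centralized controls outperform all distributed ones by an amount which does not vanish. The proofs are based on couplings and use neither entropy nor a Hopf-Cole transformation.
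\end{abstract}

\maketitle

\section{Introduction}

Consider a central planner who steers $n$ state processes on the torus $\T^d$,
\[
dX^i_t=\alpha^i_t\,dt+dW^i_t,\qquad \hm^n_t=\frac1n\sum_{i=1}^n\delta_{X^i_t},
\]
and who seeks to minimize
\begin{equation}\label{intro}
\E\bigg[\int_0^T\bigg(\frac1n\sum_{i=1}^nL(t,X^i_t,\hm^n_t,\alpha^i_t)+\frac1{n^2}\sum_{i<j}w_n(X^i_t-X^j_t)\bigg)dt+G(\hm^n_T)\bigg].
\end{equation}
If $w_n$ is a fixed continuous function, the limit $n\to\infty$ commutes with the optimization, and it leads to the optimal control of McKean-Vlasov dynamics. Lacker \cite{lacker} proved this for very general coefficients. His basic hypothesis is that the interaction is \emph{nonlocal}, meaning continuous in the measure for a Wasserstein metric.

Much of the mean field literature is concerned instead with \emph{local} costs, of which $\int m_t(x)^2dx$ is the prototype \cite{lasrylions,cgpt,achdou}. These are meant to describe agents who react only to close neighbors, or who must not collide. The corresponding choice in \eqref{intro} is $w_n=\e_n^{-d}w(\cdot/\e_n)$ with $\e_n\to0$, or else the constraint $|X^i-X^j|\ge\e_n$. If all particles use the same smooth feedback, the pair cost tends to $\frac12\int w\int_0^T\!\int m_t^2$, however fast $\e_n$ vanishes. The planner, though, can also push apart the pairs which happen to be close. A fraction $n\e_n^d$ of the particles has a neighbor within distance $\e_n$, and overcoming the noise at that distance takes a drift of size $1/\e_n$. If $L$ grows like $|a|^q$, this suggests that the relevant parameter is
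\[
\kappa=\lim_{n\to\infty}n\e_n^{d-q}.
\]

The goal of this paper is to carry out the limit theory for every value of $\kappa$. Theorem \ref{th:main} shows that the limit is a McKean-Vlasov control problem with the local cost $\frac12c_\kappa\int m_t^2$. For $\kappa=\infty$ the constant is the expected one, $\int w$. For $\kappa=0$ the interaction disappears. In between, $c_\kappa$ is the value of a stationary control problem for two particles, and it lies strictly between $0$ and $\int w$. The range of validity of the mean field approximation is thus set by the coercivity exponent of the cost. The theorem also derives local mean field control from collision avoidance. For example, if $L$ behaves like $|a|^q/q$ for large $a$, then keeping the particles $\e_n$ apart produces the local cost with
\begin{equation}\label{explicit}
c_\kappa=\kappa\,|S^{d-1}|\left(\frac{q(d-q)}{2(q-1)}\right)^{q-1}.
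\end{equation}

The nonlocal theory has been extended to common noise \cite{dpt} and made quantitative \cite{cdjs,ddj}, with optimal rates for Wasserstein-Lipschitz costs obtained by Munoz \cite{munoz}. Under regularity assumptions, distributed controls are nearly optimal \cite{jacksonlacker}; Theorem \ref{th:dist} shows that here they are not, unless $\kappa=\infty$. Shrinking ranges have been studied mainly in the moderate regime of Oelschl\"ager \cite{oel}, where each particle has many neighbors. See \cite{card} for games and \cite{cww} for a control problem. Djete \cite{djete} recently reached the full moderate range $n\e_n^d\to\infty$ for games. Our critical range lies far below this.

The closest precedent comes from physics. For exactly quadratic cost and infinite horizon, the Hopf-Cole transformation turns \eqref{intro} into the ground state problem for a Bose gas. Our scale and constant for $q=2$, $d=3$ are then those of the Gross-Pitaevskii limit of Lieb, Seiringer and Yngvason \cite{lsy}, which builds on Dyson's work \cite{dyson}. Adams, Bru and K\"onig \cite{abk} studied the associated Brownian model, and showed that product states see $\int w$ in place of the scattering length. Albeverio et al.\ \cite{advru} developed the link with ergodic McKean-Vlasov control. Capacities likewise appear as effective coefficients in perforated domains \cite{cm} and for annihilating Brownian spheres \cite{sznitman}. The arguments for the Bose gas rest on a linear Schr\"odinger operator, which is unavailable for non-quadratic costs. For $q<2$ the cost does not even bound the relative entropy or the Fisher information. We know of no earlier identification of the threshold or of the limit for non-quadratic costs.

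Our lower bound begins with a local equilibrium estimate, in the spirit of the one and two block estimates of \cite{gpv}, which needs only an $L^1$ bound on the controls. The cost of the large controls is then charged to isolated pairs, whose occupation measure is compared with the two-particle problem. For the upper bound we start from independent particles, displace close pairs, and undo the displacement shortly afterwards. Hard constraints require in addition a way to untangle clusters. For this we adapt the projection from a random center of Federer and Fleming \cite{ff}, as used for Sobolev maps in \cite{hkl}.

Several questions are not addressed. The volatility is constant and uncontrolled, the interaction is repulsive, and we obtain no rates. The case $q\ge d$ is treated only in Remark \ref{re:q}.

Section \ref{se:setup} formulates the control problems and states the results. Section \ref{se:two} collects the estimates for two particles. The lower bound is proved in Section \ref{se:lower} and the upper bound in Section \ref{se:upper}. Section \ref{se:proofs} combines them.

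\section{Model setup and main results}\label{se:setup}

Let $\T^d=\R^d/\mathbb Z^d$, with distance $|x-y|$, and let $p_t$ be the transition density of Brownian motion on $\T^d$. Write $B_r$ for the open centered ball of $\R^d$. Functions supported in $B_{1/2}$ are also regarded as functions on $\T^d$, and measures are identified with their densities. Endow $\P(\T^d)$ with weak convergence and $\M=C([0,T];\P(\T^d))$ with uniform convergence. For $m\in\M$ set
\[
Q(m)=\int_0^T\!\!\int_{\T^d}m_t(x)^2\,dx\,dt\in[T,\infty],
\]
with $Q(m)=\infty$ if $m$ has no density. We use the convention $0\cdot\infty=0$, and $q'=q/(q-1)$.

\begin{assumption}{\textbf{A}}
{\ }
\begin{enumerate}
\item[(A.1)] $d\ge2$, $1<q<d$, and the initial law $\lambda\in\P(\T^d)$ has a bounded density.
\item[(A.2)] The functions $L:[0,T]\times\T^d\times\P(\T^d)\times\R^d\to\R$ and $G:\P(\T^d)\to\R$ are continuous, and $L$ is convex in its last argument.
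\item[(A.3)] There is a convex function $\ell:\R^d\to[0,\infty)$, positively homogeneous of degree $q$ and vanishing only at $0$, such that $L(t,x,m,a)/\ell(a)\to1$ as $|a|\to\infty$, uniformly in $(t,x,m)$.
\end{enumerate}
\end{assumption}

No symmetry of $\ell$ and no convexity in $m$ is assumed. A continuous drift $b(t,x,m)$ in the state equation can be absorbed by replacing $a$ with $a-b$ in $L$.

\begin{assumption}{\textbf{B}}
The ranges $\e=\e_n>0$ tend to zero, and $\kappa_n=n\e_n^{d-q}$ converges to some $\kappa\in[0,\infty]$. One of the following holds:
\begin{enumerate}
\item[(B.1)] (Soft case.) $w:\R^d\to[0,\infty)$ is continuous, even, compactly supported, and not zero.
\item[(B.2)] (Hard case.) $w=\infty\cdot1_{B_1}$.
\end{enumerate}
\end{assumption}

Both assumptions are in force throughout.

\subsection{$n$-state control problems}
An \emph{$n$-state control} consists of a filtered probability space carrying independent Wiener processes $W^1,\ldots,W^n$, i.i.d.\ $\F_0$-measurable initial states $X^i_0$ of law $\lambda$, and progressively measurable processes $\alpha^i$ with $\E\int_0^T|\alpha^i_t|^qdt<\infty$. The states are $X^i_t=X^i_0+\int_0^t\alpha^i_sds+W^i_t$, and $\hm^n=(\hm^n_t)_{t\in[0,T]}$ is a random element of $\M$.

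In the soft case the cost $J_n$ is \eqref{intro} with $w_n=\e^{-d}w(\cdot/\e)$. We write $\Pi_n$ for the part of $J_n$ which involves $w_n$. In the hard case $J_n$ is \eqref{intro} without this part, $\Pi_n=0$, and we set $J_n=\infty$ unless almost surely
\begin{equation}\label{constraint}
|X^i_t-X^j_t|\ge\e\quad\text{for all }i\ne j\text{ and }t\in[\tau_n,T],\qquad\tau_n:=n^{-2/d}.
\end{equation}
The vanishing delay $\tau_n$ is needed because independent initial states may overlap. Let $V_n$ be the infimum of $J_n$. A sequence of controls is \emph{near-optimal} if $J_n-V_n\to0$.

\subsection{The two-state problem}
The difference of two states has generator $\Delta$ plus a drift $\beta$, and the cheapest way to produce this drift costs
\[
\hat\ell(\beta)=\min\{\ell(a^1)+\ell(a^2):a^1-a^2=\beta\}.
\]
This function is convex, $q$-homogeneous and comparable to $|\beta|^q$. For a Radon measure $\rho\ge0$ and a vector measure $F$ on $\R^d$, let $\EE(\rho,F)=\int\hat\ell(dF/d\rho)\,d\rho$ if $F\ll\rho$, and $\EE(\rho,F)=\infty$ otherwise. The functional $\EE$ is jointly convex, vaguely lower semicontinuous, and nonincreasing in $\rho$.

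A \emph{profile} is a pair of smooth functions $(\rho,F)$ on $\R^d$ such that $\rho\ge0$, both $\rho-1$ and $F$ have compact support, and $\Delta\rho=\dv F$. Thus $\rho$ is a stationary density for the drift $F/\rho$. Define $c_0=0$, $c_\infty=\int w$, and
\begin{equation}\label{cell}
c_\kappa=\inf\Big\{\kappa\,\EE(\rho,F)+\int w\rho\ :\ (\rho,F)\text{ is a profile}\Big\},\qquad0<\kappa<\infty.
\end{equation}

\begin{proposition}\label{pr:c}
The map $\kappa\mapsto c_\kappa$ is nondecreasing and continuous on $[0,\infty]$, and $0<c_\kappa<c_\infty$ for $0<\kappa<\infty$. If $\ell(a)=|a|^q/q$ and $w$ is radial, then for such $\kappa$
\[
c_\kappa=\inf\Big\{\kappa\Big(\frac q2\Big)^{q-1}\int|\nabla f|^q+\int wf^q\ :\ f\ge0,\ 1-f\in W^{1,q}(\R^d)\text{ has compact support}\Big\},
\]
and in the hard case this equals \eqref{explicit}.
\end{proposition}

\subsection{The mean field control problem}
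A \emph{mean field control} is a pair $(m,\alpha)$, with $m\in\M$ and $\alpha\in L^q(m_t(dx)dt;\R^d)$, which solves in the sense of distributions
\begin{equation}\label{FP}
\partial_tm=\tfrac12\Delta m-\dv(\alpha m),\qquad m_0=\lambda.
\end{equation}
For $c\in[0,\infty)$ its cost is
\[
J^c(m,\alpha)=\int_0^T\!\!\int L(t,x,m_t,\alpha_t(x))\,m_t(dx)\,dt+G(m_T)+\frac c2\,Q(m).
\]
The infimum $V(c)$ is finite. Let $\M^*(c)$ be the set of flows $m$ of optimal pairs.

\subsection{The main limit theorems}

\begin{theorem}\label{th:main}
If $c_\kappa<\infty$, then $V_n\to V(c_\kappa)$. For any near-optimal sequence of controls, the laws of $\hm^n$ are precompact in $\P(\M)$, and every limit is concentrated on $\M^*(c_\kappa)$. If $c_\kappa=\infty$, that is, in the hard case with $\kappa=\infty$, then $V_n\to\infty$.
\end{theorem}

In particular $\M^*(c_\kappa)$ is nonempty when $c_\kappa<\infty$. If it is a singleton, then $\hm^n$ converges in probability.

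\begin{theorem}\label{th:converse}
If $c_\kappa<\infty$, then every probability measure concentrated on $\M^*(c_\kappa)$ is the limit of the laws of $\hm^n$ along some near-optimal sequence.
\end{theorem}

Call an $n$-state control \emph{distributed} if the pairs $(X^i,\alpha^i)$ are independent, and let $V^{\rm dist}_n$ be the infimum of $J_n$ over such controls.

\begin{theorem}\label{th:dist}
In the soft case, $V_n^{\rm dist}\to V(c_\infty)$ for every $\kappa$, and
\[
\lim_{n\to\infty}(V_n^{\rm dist}-V_n)=V(c_\infty)-V(c_\kappa)\ge\tfrac T2(c_\infty-c_\kappa).
\]
Hence this limit vanishes if and only if $n\e_n^{d-q}\to\infty$.
\end{theorem}

\section{Estimates for the two-state problem}\label{se:two}

Let $g$ be the kernel of $(1-\Delta)^{-1}$ on $\R^d$, so that $g>0$ and $\int g=1$. For $\gamma>0$ the kernel of $(\gamma^2-\Delta)^{-1}$ is $g_\gamma=\gamma^{d-2}g(\gamma\,\cdot)$. Let $g_0$ be the fundamental solution of $-\Delta$. Then $|\nabla g_\gamma(z)|\le C|z|^{1-d}$ for all $\gamma\ge0$, and $\nabla g_\gamma\to\nabla g_0$ pointwise as $\gamma\to0$.

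\subsection{Lower estimates}

\begin{lemma}\label{le:morrey}
Suppose $E=\EE(\rho,F)$ and $A=\sup_{r\ge1}r^{-d}\rho(B_r)$ are finite. Then
\begin{equation}\label{tail}
\int(r+|z|)^{1-d}\,|F|(dz)\le Cr^{1-d/q}E^{1/q}A^{1/q'},\qquad r\ge1.
\end{equation}
If also $\rho=u-\nabla g_\gamma*F$ for some $\gamma\ge0$ and some function $u\ge0$ with $\sup_{r\ge1}r^{-d}\int_{B_r}u\le A_0$, then $A\le C(A_0+E)$. The constant depends only on $d$ and $\ell$.
\end{lemma}

\begin{proof}
Since $q<d$, we have $(d-1)q'>d$. Summing over dyadic annuli gives
\[
\int(r+|z|)^{(1-d)q'}\rho(dz)\le CAr^{d-(d-1)q'},
\]
and H\"older's inequality yields \eqref{tail}. Next test the identity against $\chi_r=r^{-d}\chi(\cdot/r)$, where $\chi$ is smooth and $1_{B_1}\le\chi\le1_{B_2}$. As $|\nabla g_\gamma*\chi_r|\le C(r+|z|)^{1-d}$, we get $A\le CA_0+CE^{1/q}A^{1/q'}$. Conclude by Young's inequality.
\end{proof}

\subsection*{Proof of Proposition \ref{pr:c}}
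On $(0,\infty)$ the map is concave and nondecreasing. Take a smooth $f\ge0$ which vanishes on the support of $w$ and equals $1$ outside a ball, and an integer $k\ge q$. The profile $(f^k,\nabla f^k)$ shows that $c_\kappa\le C\kappa$.

Every profile satisfies $\rho=1-\nabla g_0*F$. By Lemma \ref{le:morrey}, for $v\in C_c(\R^d)$,
\[
\Big|\int v(\rho-1)\Big|\le C_v\,\EE(\rho,F)^{1/q}\big(1+\EE(\rho,F)\big)^{1/q'}.
\]
Choosing $0\le v\le w$ shows that $c_\kappa>0$. In the soft case, near-minimizers have $\EE\le C/\kappa$, so $v=w$ gives $c_\kappa\to\int w$ as $\kappa\to\infty$. In the hard case $c_\kappa=\kappa c_1$. To see that $c_\kappa<\int w$ in the soft case, use $\rho=1-s\phi$ and $F=\nabla\rho$, where $\phi\in C_c^\infty$ and $\int w\phi>0$. The gain is of order $s$ and the cost is $O(s^q)$.

If $\ell(a)=|a|^q/q$, then $\hat\ell(\beta)=2^{1-q}|\beta|^q/q$. For radial $w$, averaging a profile over the orthogonal group does not increase its cost, and a radial profile has $F=\nabla\rho$. Substituting $\rho=f^q$ and smoothing gives the formula. Finally, the $q$-capacity of $B_1$ is $|S^{d-1}|((d-q)/(q-1))^{q-1}$. \hfill\qedsymbol

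\medskip
The next lemma compares \eqref{cell} with a slowly discounted problem whose source is far from the origin.

\begin{lemma}\label{le:liminf}
Let $\gamma_n\downarrow0$. Let $\sigma_n\to\sigma$ weakly, where these are finite measures supported in a fixed compact subset of $\R^d\setminus\{0\}$, and set $\theta=\int g\,d\sigma$. Suppose the finite measures $\rho_n\ge0$ and $F_n$ satisfy
\begin{equation}\label{resolvent}
\rho_n=(g*\sigma_n)(\gamma_n\,\cdot)-\nabla g_{\gamma_n}*F_n.
\end{equation}
Let $0<\kappa'<\infty$. In the soft case,
\[
\liminf_{n\to\infty}\Big(\kappa'\EE(\rho_n,F_n)+\int w\,d\rho_n\Big)\ge c_{\kappa'}\theta.
\]
In the hard case the same holds without the term $\int w\,d\rho_n$, provided $\rho_n(B_1)\to0$.
\end{lemma}

\begin{proof}
Assume $\theta>0$, and pass to a subsequence which attains the limit inferior and has $\EE(\rho_n,F_n)$ bounded. The functions $g*\sigma_n$ are bounded in $L^1$ and uniformly bounded near $0$. Hence Lemma \ref{le:morrey} gives $\rho_n(B_r)\le Cr^d$ for $r\ge1$. Along a further subsequence $(\rho_n,F_n)\to(\rho,F)$ vaguely. The tail bound \eqref{tail} lets us pass to the limit in \eqref{resolvent}, so
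\[
\rho=\theta-\nabla g_0*F,\qquad\Delta\rho=\dv F.
\]
In the hard case $\rho(B_1)=0$. By lower semicontinuity it suffices to show that $\kappa'\EE(\rho,F)+\int w\,d\rho\ge c_{\kappa'}\theta$.

Lemma \ref{le:morrey}, centered at an arbitrary point, shows that $\sup_z\rho(z+B_1)<\infty$. Convolve $(\rho,F)$ with a mollifier of radius $r$. This does not increase $\EE$, and in the soft case it changes $\int w\,d\rho$ by $o(1)$ as $r\to0$. In the hard case the new $\rho$ vanishes on $B_{1-r}$, and a dilation restores the radius $1$ while multiplying $\EE$ by $(1-r)^{q-d}$. We may therefore assume that $(\rho,F)$ is smooth and that $\rho$ is bounded and Lipschitz.

Now $F\in L^q$, since $\rho$ is bounded and $\EE(\rho,F)<\infty$. The Hardy-Littlewood-Sobolev and Calder\'on-Zygmund inequalities give $\rho-\theta\in L^{dq/(d-q)}$ and $\nabla\rho\in L^q$. In particular $\rho\to\theta$ at infinity, and $v=F-\nabla\rho$ is a divergence free field in $L^q$.

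Let $\zeta_k=\chi(\cdot/k)$, with $\chi$ as above, and let $O_k=\{k/2<|z|<3k\}$. Bogovski\u\i's theorem \cite[Section III.3]{galdi} and scaling provide $y_k\in C_c^\infty(O_k)$ with
\[
\dv y_k=\nabla\zeta_k\cdot v,\qquad\|y_k\|_q\le Ck\|\nabla\zeta_k\cdot v\|_q\le C\|v\|_{L^q(O_k)}.
\]
Set $\rho^k=\theta+\zeta_k(\rho-\theta)$ and $F^k=\nabla\rho^k+\zeta_kv-y_k$. Then $(\rho^k,F^k)/\theta$ is a profile, and $(\rho^k,F^k)=(\rho,F)$ on $B_{k/2}$. Outside $B_{k/2}$ we have $\rho^k\ge\theta/2$ for large $k$. The $L^q$ norm of $F^k$ there tends to zero, because $\|\nabla\zeta_k\|_d$ is constant and so $\|(\rho-\theta)\nabla\zeta_k\|_q\to0$. Thus the cost of $(\rho^k,F^k)$, which is at least $c_{\kappa'}\theta$, converges to that of $(\rho,F)$.
\end{proof}

\subsection{A strategy which restores the positions}
Let $\mathsf B$ be a $d$-dimensional Wiener process. A \emph{pair strategy} with horizon $H$ and radius $K$ consists of bounded progressively measurable functionals $a^1,a^2$ of $(z,\mathsf B)$ which vanish for $|z|>K$ and satisfy
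\[
\int_0^Ha^1_s\,ds=\int_0^Ha^2_s\,ds=0.
\]
For such a strategy define
\[
Z_s=z+\sqrt2\,\mathsf B_s+\int_0^s(a^1_r-a^2_r)\,dr,\qquad\A[\xi]=\frac1H\int_{\R^d}\E\int_0^H\xi_s\,ds\,dz.
\]

\begin{lemma}\label{le:strategy}
There is $\nu=\nu(d,q)\in(0,1)$ with the following property. Let $(\rho,F)$ be a profile with $\EE(\rho,F)<\infty$, and let $0\le v\in C_c(\R^d)$. For each large $S$ there is a pair strategy with $|\int_0^sa^k|\le S^2$ for $k=1,2$ and all $s$, such that
\[
\A[\ell(a^1)+\ell(a^2)]\le\EE(\rho,F)+O(S^{-\nu}),\qquad\A[v(Z)]\le\int v\rho+O(S^{-\nu}).
\]
If $\rho=0$ near the support of $v$, then also $\A[v(Z)(|a^1|^q+|a^2|^q)]=O(S^{-\nu})$.
\end{lemma}

\begin{proof}
Put $\delta=S^{-\nu}$ and $\beta=F/(\rho+\delta)$. Take $H=S+S^{1/2}+S^{1/4}$, and first ignore the radius $K$. On $[0,S]$ let $(a^1,a^2)$ be a measurably chosen minimizer in the definition of $\hat\ell(\beta(Z_s))$. For the next $S^{1/2}$ units of time use no control. For the last $S^{1/4}$ units use $a^k=-S^{-1/4}\int_0^Sa^k_sds$. Since $|\beta|\le C/\delta$, the displacements are at most $S^2$.

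The generator $\Delta+\beta\cdot\nabla$ has the invariant density $\rho+\delta$, with values in $[\delta,C]$. Its semigroup and the adjoint semigroup both dissipate $\int f^2(\rho+\delta)$ at the rate $2\int|\nabla f|^2(\rho+\delta)$. Nash's argument \cite{nash} then bounds the transition density by $C\delta^{-C}s^{-d/2}$. Let $\mathcal O$ be the time spent by $Z$ up to $S$ in a fixed ball containing the supports of $F$ and $v$. We obtain $\sup_z\E\,\mathcal O\le C\delta^{-C}\log S$. Also $dz\le\delta^{-1}(\rho+\delta)dz$, so $\int\E\,\mathcal O\,dz\le CS/\delta$. The Markov property gives $\E\,\mathcal O^k\le k!\,\E\,\mathcal O\,(\sup_z\E\,\mathcal O)^{k-1}$ for integers $k$, whence
\begin{equation}\label{occ}
\int\E\,\mathcal O^q\,dz\le C\delta^{-C}S(\log S)^C.
\end{equation}

For the first phase, let $f$ be $v$ or $\hat\ell(\beta)$, and write $1+\delta=(\rho+\delta)+(1-\rho)$. By invariance,
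\[
\int\E\int_0^Sf(Z_s)\,ds\,dz\le S\int f(\rho+\delta)+C\delta^{-C}\log S.
\]
Here $\int\hat\ell(\beta)(\rho+\delta)\le\EE(\rho,F)$. In the second phase the image of $dz\otimes\PP$ under $Z_s$ has density at most $C/\delta$, so $v$ contributes at most $CS^{1/2}/\delta$.

In the third phase the controls contribute at most $C\delta^{-C}S^{1-(q-1)/4}(\log S)^C$, by \eqref{occ}. On $\{\mathcal O=0\}$ the process $Z$ is uncontrolled, so $v$ contributes at most $S^{1/4}\int v$. The $dz\otimes\PP$ measure of $\{\mathcal O>0\}$ is at most the expected volume of a Wiener sausage, which is $O(S)$. Given the past up to time $S$, the density of $Z_s$ in the third phase is at most $CS^{-d/4}\le CS^{-1/2}$. So on this set $v$ contributes $O(S^{3/4})$.

For small $\nu$ all the errors are $O(S^{1-\nu})$. If $\rho=0$ near the support of $v$, then $F=0$ there, so $v(Z)a^k$ vanishes before the third phase. This gives the last claim. Finally, set $a^1=a^2=0$ for $|z|>K$. For large $K$ this adds at most $S^{-\nu}$ to $\A[v(Z)]$.
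\end{proof}

\section{Limits of $n$-state controls}\label{se:lower}

By assumption \textbf{A}, any sequence of controls with $\sup_nJ_n<\infty$ satisfies
\begin{equation}\label{moment}
\sup_n\frac1n\sum_{i=1}^n\E\int_0^T|\alpha^i_t|^q\,dt<\infty.
\end{equation}
This bound and H\"older's inequality control the average modulus of continuity of the paths. Hence the laws of $\hm^n$ are tight in $\M$.

Say that a pair $\{i,j\}$ is \emph{$r$-isolated} in a configuration $(x_1,\ldots,x_n)$ if $|x_i-x_j|\le r$ and no third point lies within distance $r$ of $x_i$ or $x_j$. Each index belongs to at most one such pair.

\subsection{Local equilibrium}
At the typical distance between particles, the planner cannot make isolated pairs rarer than they would be in a Poisson process.

\begin{lemma}\label{le:local}
Consider systems of $N\to\infty$ controlled states with arbitrary initial laws, with $\frac1N\sum_i\E\int_0^T|\alpha^i_t|dt$ bounded, and with $\hm^N\to m$ in law. Then a.s.\ $m_t$ has a density for a.e.\ $t$.

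Let $R=R_N$ satisfy $NR^d\to\delta\in(0,\infty)$. Let $\varphi\ge0$ be continuous and even with compact support in $B_K$, and let $\I_t$ be the set of $KR$-isolated pairs at time $t$. For $0<T_0<T_1\le T$,
\[
\liminf_{N\to\infty}\frac2{N^2R^d}\,\E\int_{T_0}^{T_1}\sum_{\{i,j\}\in\I_t}\varphi\Big(\frac{X^i_t-X^j_t}R\Big)dt\ \ge\ \int\varphi\cdot\E\int_{T_0}^{T_1}\!\!\int m_t^2\,e^{-2|B_{3K}|\delta m_t}\,dx\,dt.
\]
\end{lemma}

\begin{proof}
Set $h=R^{3/2}$, so that $R^2\ll h\ll R$.

\textbf{Step 1: Convergence of densities.} For $t>r>0$, It\^o's formula gives
\[
\hm^N_t*p_h-\hm^N_{t-r}*p_{h+r}=-\frac1N\sum_i\int_{t-r}^t\nabla p_{h+t-s}(\cdot-X^i_s)\cdot(\alpha^i_s\,ds+dW^i_s).
\]
Since $\|\nabla p_s\|_1\le Cs^{-1/2}$, the drift term is $O(\sqrt r)$ in $L^1(\PP\otimes dt\otimes dx)$. The martingale term has mean squared $L^2(dx)$ norm at most
\[
\frac1N\int_0^r\|\nabla p_{h+s}\|_2^2\,ds\le\frac{\|p_h\|_2^2}N=O(R^{d/4}).
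\]
Realize the flows $\hm^N$ on one space so that they converge a.s. For fixed $r$, the function $\hm^N_{t-r}*p_{h+r}$ then converges uniformly and boundedly. Hence $\hm^N_t*p_h$ is Cauchy in $L^1(\PP\otimes dt\otimes dx)$, and its limit must be $m$. This proves the first claim. It also shows that $u^N_t:=\hm^N_{t-h}*p_h\to m_t$ in $L^1$ for $t\in[T_0,T_1]$.

\textbf{Step 2: Independent particles.} Let $\bar X^i=X^i_{t-h}+W^i_t-W^i_{t-h}$. Given $\F_{t-h}$, these points are independent, and their densities $p^i$ have average $u^N_t$. Let $\bar\I$ be the set of ordered pairs $(i,j)$ with $|\bar X^i-\bar X^j|<KR$ and with no third point within $3KR$ of $\bar X^i$. The conditional mean of $\sum_{\bar\I}\varphi((\bar X^i-\bar X^j)/R)$ is
\[
\sum_{i\ne j}\iint p^i(x)p^j(y)\,\varphi\Big(\frac{x-y}R\Big)\prod_{l\ne i,j}\big(1-p^l(x+B_{3KR})\big)\,dx\,dy.
\]
Each $p^l$ gives mass $O(R^{d/4})$ to balls of radius $3KR$. So we may add the terms $i=j$ at a cost $o(N)$, and we may use $1-s\ge e^{-2s}$. After division by $N^2R^d$, the conditional mean is at least
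\[
\int u^N_t\,\big(u^N_t*R^{-d}\varphi(\cdot/R)\big)\exp\big(-2Nu^N_t(x+B_{3KR})\big)\,dx-o(1).
\]
Step 1 and Fatou's lemma give the stated bound with the sum over $\bar\I$ in place of twice the sum over $\I_t$.

\textbf{Step 3: Comparison.} Fix $\eta<K/2$, and call $l$ \emph{stray} if $|X^l_t-\bar X^l|>\eta R$. The expected time integral of the number of stray indices is $O(Nh/\eta R)=o(N)$. Call $(i,j)\in\bar\I$ \emph{spoiled} if $i$ or $j$ is stray, or if $X^l_t$ is within $3KR$ of $\bar X^i$ for some stray $l$. The points $\bar X^i$ coming from different unordered pairs are $3KR$-separated. Thus each stray index spoils a bounded number of pairs.

If $(i,j)$ is not spoiled, no third $X^l_t$ lies within $KR$ of $X^i_t$ or $X^j_t$. So either $\{i,j\}\in\I_t$ or $\varphi((X^i_t-X^j_t)/R)=0$. Replacing $\bar X$ by $X_t$ changes $\varphi$ by at most its modulus of continuity at $2\eta$, and $\bar\I$ has at most $N$ elements. Let $N\to\infty$ and then $\eta\to0$.
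\end{proof}

\subsection{The cost of short range interactions}
The next proposition is the key lower bound. Only arbitrarily large controls appear in it, so the rest of the running cost is left over for the macroscopic motion.

\begin{proposition}\label{pr:defect}
Suppose $c_\kappa<\infty$. Consider controls satisfying \eqref{moment}, and \eqref{constraint} in the hard case, with $\hm^n\to m$ in law. For every $M<\infty$,
\[
\liminf_{n\to\infty}\bigg(\frac1n\sum_{i=1}^n\E\int_0^T\ell(\alpha^i_t)1_{\{|\alpha^i_t|>M\}}\,dt+\Pi_n\bigg)\ge\frac{c_\kappa}2\,\E\,Q(m).
\]
\end{proposition}

\begin{proof}
Assume $\kappa>0$. Passing to a subsequence, we may assume that the left side is a limit $\Lambda$, and that $n\e^d$ either stays bounded below or tends to zero. Fix $0<T_0<T_1<T$.

\textbf{Case 1: $n\e^d$ is bounded below.} Then $\kappa=\infty$, so we are in the soft case. For small $\delta$, draw $N=\lfloor\delta\e^{-d}\rfloor\le n$ distinct indices uniformly at random, independently of the system. The empirical flow of the sample is tight, and at each time it is close to $\hm^n_t$ by the law of large numbers. So it also converges in law to $m$. Sampling preserves the expected average of $w_n$ over pairs. Apply Lemma \ref{le:local} to the sample with $R=\e$ and $\varphi=w$. Letting $\delta\to0$, $T_0\to0$ and $T_1\to T$ gives $\liminf\Pi_n\ge\frac12\int w\cdot\E\,Q(m)$.

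\textbf{Case 2: $n\e^d\to0$.} Fix $0<\kappa'<\kappa$ and $\delta>0$. Let $R=(\delta/n)^{1/d}$ and $\gamma=\e/R\to0$. Let $\psi:\R^d\to[0,1]$ be continuous and even with compact support in $B_K\setminus\{0\}$. Continue the system after $T$ with zero control.

For $i<j$ with $\{i,j\}\in\I_t$, let $(Z_s)_{s\ge t}$ be the continuous lift of $X^i_s-X^j_s$ to $\R^d$ with $|Z_t|\le KR$. For a quantity $\xi$ attached to such a pair, write
\[
\langle\xi\rangle=\frac2{n^2}\,\E\int_{T_0}^{T_1}\sum_{\{i,j\}\in\I_t}\psi(Z_t/R)\,\xi\,dt.
\]
Define measures on $\R^d$ by $\int\phi\,d\sigma_n=R^{-d}\langle\phi(Z_t/R)\rangle$ and
\begin{align*}
\int\phi\,d\rho_n&=\e^{-d}\Big\langle\int_t^\infty R^{-2}e^{-(s-t)/R^2}\phi(Z_s/\e)\,ds\Big\rangle,\\
\int\phi\,dF_n&=\e^{-d}\Big\langle\int_t^\infty R^{-2}e^{-(s-t)/R^2}\phi(Z_s/\e)\,\e(\alpha^i_s-\alpha^j_s)\,ds\Big\rangle.
\end{align*}
The event $\{i,j\}\in\I_t$ is $\F_t$-measurable. It\^o's formula therefore gives
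\[
\int(\gamma^2\phi-\Delta\phi)\,d\rho_n-\int\nabla\phi\cdot dF_n=\gamma^2\e^{-d}\langle\phi(Z_t/\e)\rangle.
\]
Inverting $\gamma^2-\Delta$ yields \eqref{resolvent}. There are at most $n/2$ isolated pairs, so $\sigma_n$ has mass at most $T/\delta$. Along a subsequence $\sigma_n\to\sigma$. Lemma \ref{le:local} with $\varphi=g\psi$ gives
\begin{equation}\label{theta}
\theta:=\int g\,d\sigma\ge\int g\psi\cdot\E\int_{T_0}^{T_1}\!\!\int m_t^2\,e^{-2|B_{3K}|\delta m_t}\,dx\,dt.
\end{equation}

The total weight with which particle $i$ is counted at time $s$ is
\[
\omega^i_s=\int_{T_0}^{T_1}1_{\{t\le s\}}R^{-2}e^{-(s-t)/R^2}\sum_{j:\{i,j\}\in\I_t}\psi\Big(\frac{X^i_t-X^j_t}R\Big)\,dt\le1.
\]
Moreover $\frac1n\sum_i\E\int_0^T\omega^i_sds\le\delta\,\sigma_n(\R^d)\le C_\psi\delta\int g\,d\sigma_n$. Use Jensen's inequality and $\hat\ell(a^1-a^2)\le\ell(a^1)+\ell(a^2)$ to get
\begin{align*}
\frac{\kappa_n}2\EE(\rho_n,F_n)&\le\frac1n\sum_i\E\int_0^T\omega^i_s\,\ell(\alpha^i_s)\,ds\\
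&\le\frac1n\sum_i\E\int_0^T\ell(\alpha^i_s)1_{\{|\alpha^i_s|>M\}}\,ds+C_{M,\psi}\,\delta\int g\,d\sigma_n.
\end{align*}
Times $s>T$ contribute at most $C\e^{-d}e^{-(T-T_1)/R^2}$ to the mass of $\rho_n$. This tends to zero, since $\kappa>0$ implies $\e\ge cn^{-1/(d-q)}$. Hence $\frac12\int w\,d\rho_n\le\Pi_n+o(1)$ in the soft case, and $\rho_n(B_1)\to0$ in the hard case.

Lemma \ref{le:liminf} now gives $\Lambda\ge(\frac12c_{\kappa'}-C_{M,\psi}\delta)\theta$. Insert \eqref{theta} and let $\delta\to0$. Then let $\psi\uparrow1$ on $\R^d\setminus\{0\}$, $T_0\to0$, $T_1\to T$ and $\kappa'\uparrow\kappa$.
\end{proof}

\begin{proposition}\label{pr:lower}
Suppose $c_\kappa<\infty$ and $\sup_nJ_n<\infty$. Every subsequence has a further subsequence along which $\hm^n\to m$ in law and
\[
\liminf J_n\ge\E\,J^{c_\kappa}(m,\alpha)
\]
for some random mean field control $(m,\alpha)$.
\end{proposition}

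\begin{proof}
By \eqref{moment}, the random measures $\Theta_n=\frac1n\sum_idt\,\delta_{(X^i_t,\alpha^i_t)}$ are tight. Let $(m,\Theta)$ be a limit in law of $(\hm^n,\Theta_n)$. Disintegrate $\Theta=dt\,m_t(dx)\,\Theta_{t,x}(da)$, and let $\alpha_t(x)$ be the mean of $\Theta_{t,x}$. Apply It\^o's formula to the integral of a smooth function against $\hm^n_t$. The martingale term has variance $O(1/n)$, and the drift is uniformly integrable because $q>1$. Thus $(m,\alpha)$ solves \eqref{FP} a.s.

Fix $\eta>0$ and a continuous $\chi_M$ with $1_{B_M}\le\chi_M\le1_{B_{2M}}$. For large $M$, assumption (A.3) gives
\[
L\ge\chi_M(a)L+(1-\eta)\ell(a)1_{\{|a|>2M\}}.
\]
The first term is bounded and continuous. Proposition \ref{pr:defect} applies to the second term together with $\Pi_n$. Therefore
\[
\liminf J_n\ge\E\Big[\int\chi_M(a)L(t,x,m_t,a)\,d\Theta+G(m_T)+(1-\eta)\frac{c_\kappa}2Q(m)\Big].
\]
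Let $M\to\infty$ and $\eta\to0$, and use the convexity of $L$ in $a$.
\end{proof}

\section{Construction of $n$-state controls}\label{se:upper}

This section proves the matching upper bound.

\begin{proposition}\label{pr:upper}
Suppose $c_\kappa<\infty$ and $J^{c_\kappa}(m,\alpha)<\infty$. There are $n$-state controls with $\hm^n\to m$ in probability and $\limsup J_n\le J^{c_\kappa}(m,\alpha)$. In the soft case with $\kappa=\infty$ they can be taken distributed.
\end{proposition}

\subsection{Reduction to regular controls}
For $r>0$ let
\[
m^r_t=m_{(t-r)^+}*p_{t\wedge r},\qquad F^r_t=1_{\{t>r\}}(\alpha_{t-r}m_{t-r})*p_r.
\]
Let $(\bar m,\bar F)$ be the average of $(m^r,F^r)$ over $r\in[\delta,2\delta]$, and let $b=\bar F/\bar m$, with $b=0$ for $t\le\delta$. Then $(\bar m,b)$ solves \eqref{FP}. The drift $b$ is bounded and uniformly Lipschitz in $x$. The density $\bar m$ is bounded, and $t\mapsto\bar m_t$ is continuous in $L^2$.

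As $\delta\to0$ we have $\bar m\to m$ in $\M$, and $Q(\bar m)\le Q(m)+2\delta\|\lambda\|_2^2$. Assumption \textbf{A} implies that $L/(1+|a|^q)$ is continuous in $(t,x,m)$, uniformly in $a$. Jensen's inequality then gives $\limsup_{\delta\to0}J^c(\bar m,b)\le J^c(m,\alpha)$.

By a diagonal argument, it suffices to prove Proposition \ref{pr:upper} for a pair $(m,b)$ with this regularity, up to an arbitrarily small error in the cost. Fix such a pair, and let
\[
dY^i_t=b(t,Y^i_t)\,dt+dW^i_t,\qquad Y^i_0=X^i_0.
\]
The processes $Y^i$ are independent with marginals $m_t$. Our controls will have the form
\[
X^i=Y^i+D^i,\qquad\alpha^i_t=b(t,Y^i_t)+\dot D^i_t,
\]
where $D^i$ is adapted and absolutely continuous with $D^i_0=0$. For $|b|$ bounded and $\eta>0$, assumption (A.3) gives
\[
L(t,x,\mu,b+a)\le L(t,x,\mu,b)+(1+\eta)\ell(a)+C_\eta1_{\{a\ne0\}}.
\]
Suppose $\sup_{i,t}|D^i_t|\to0$ in probability and $\frac1n\sum_i\int_0^T\PP(\dot D^i_t\ne0)dt\to0$. Then the law of large numbers gives $\hm^n\to m$ in probability and
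\begin{equation}\label{split}
\limsup J_n\le J^0(m,b)+\limsup\Big(\frac1n\sum_i\E\int_0^T\ell(\dot D^i_t)\,dt+\Pi_n\Big).
\end{equation}
With $D=0$ in the soft case we have $\Pi_n\to\frac12\int w\cdot Q(m)$. This settles the case $\kappa=\infty$. From now on $\kappa<\infty$, so $n\e^d\to0$.

\subsection{The soft case}\label{se:soft}
Fix a pair strategy with horizon $H$ and radius $K$, and let $t_k=kH\e^2$. For $i<j$ and each step $[t_k,t_{k+1}]$, put
\[
z=\frac{Y^i_{t_k}-Y^j_{t_k}}\e,\qquad\mathsf B_s=\frac{(W^i-W^j)_{t_k+\e^2s}-(W^i-W^j)_{t_k}}{\sqrt2\,\e},
\]
using the representative of $Y^i_{t_k}-Y^j_{t_k}$ in $[-\frac12,\frac12)^d$. If $\{i,j\}$ is $K\e$-isolated in $Y_{t_k}$, set $\dot D^i=a^1_s/\e$ and $\dot D^j=a^2_s/\e$ at time $t_k+\e^2s$. For all other indices set $\dot D^i=0$ during this step.

Then $D$ returns to zero at every $t_k$, so each step starts from independent positions. Also $|D^i|\le C\e$, $|\dot D^i|\le C/\e$ and $\PP(\dot D^i_t\ne0)\le Cn\e^d$. Hence \eqref{split} applies.

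The variable $z$ is independent of $\mathsf B$. It has density $\e^d\mathsf m_k(\e z)$, where $\mathsf m_k(y)=\int m_{t_k}(x)m_{t_k}(x-y)dx$. These functions are uniformly bounded, and $\sum_kH\e^2\mathsf m_k(\e z)\to Q(m)$ for each $z$. Summing over pairs and steps gives
\begin{equation}\label{up1}
\limsup_{n\to\infty}\frac1n\sum_i\E\int_0^T\ell(\dot D^i_t)\,dt\le\frac\kappa2\,\A[\ell(a^1)+\ell(a^2)]\,Q(m).
\end{equation}
Next let $0\le v\in C_c(\R^d)$ and $\theta\in\{0,1\}$. We claim that
\begin{multline}\label{up2}
\limsup_{n\to\infty}\frac1{n^2\e^d}\sum_{i<j}\E\int_0^Tv\Big(\frac{X^i_t-X^j_t}\e\Big)\big(1+\theta|\e\dot D^i_t|^q+\theta|\e\dot D^j_t|^q\big)\,dt\\
\le\frac12\,\A\big[v(Z)(1+\theta|a^1|^q+\theta|a^2|^q)\big]\,Q(m).
\end{multline}
The integrand is at most $C1_{\{|Y^i_t-Y^j_t|\le C\e\}}$. Given $Y^i$ and $Y^j$, the probability that a third particle lies within $K\e$ of either at time $t_k$ is $O(n\e^d)$. So this event contributes $O(n\e^d)$.

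Outside this event, $i$ and $j$ follow the pair strategy, which is zero if $|z|>K$. Then $(X^i-X^j)/\e=Z_s+O(\e)$, the error being due to $b$. Increments which wind around the torus in one step have probability $O(e^{-c/\e^2})$ and are negligible. Since $|Z_s-z-\sqrt2\,\mathsf B_s|\le C$, dominated convergence yields \eqref{up2}.

Now take a profile which is nearly optimal in \eqref{cell}. If $\kappa=0$, take one with finite $\EE$ which vanishes on the support of $w$. Use the strategy of Lemma \ref{le:strategy} with $v=w$ and $S$ large. Then \eqref{split}, \eqref{up1} and \eqref{up2} with $\theta=0$ prove Proposition \ref{pr:upper} in the soft case.

\subsection{The hard case}
Increasing $\e$ only strengthens the constraint, and $c_\kappa\to0$ as $\kappa\to0$. So we may assume $0<\kappa<\infty$. Then $\e$ and $n\e^d$ are comparable to negative powers of $n$.

Fix $\eta\in(0,1/10)$. Dilating a nearly optimal profile gives a profile with $\rho=0$ on $B_{1+10\eta}$ and
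\[
\kappa\EE(\rho,F)\le(1+10\eta)^{d-q}(c_\kappa+\eta).
\]
Choose a continuous $v$ with $1_{\{|z|\le1+8\eta\}}\le v\le1_{B_{1+9\eta}}$. Apply the construction of Section \ref{se:soft} with the strategy of Lemma \ref{le:strategy}, and call the result $X'=Y+D'$. Let $N^{ij}_t$ be the event $|X'^i_t-X'^j_t|\le(1+8\eta)\e$. By \eqref{up2},
\begin{equation}\label{near}
\limsup_{n\to\infty}\frac1{n^2\e^d}\sum_{i\ne j}\E\int_0^T1_{N^{ij}_t}\big(1+|\e\dot D'^i_t|^q\big)\,dt\le CS^{-\nu},
\end{equation}
with $C$ independent of $S$. Collisions are thus rare, and we now remove them altogether by a further displacement $D''$.

\textbf{Step 1: Smoothing.} Let $\Psi(u)=(\eta^2-|u|^2)^{-1}$ on $B_\eta$, and let
\[
dU^i_t=-\e^{-2}\nabla\Psi(U^i_t)\,dt+\e^{-1}dW^i_t.
\]
Start these processes independently from the invariant law, which is proportional to $e^{-2\Psi}$. They never leave $B_\eta$, and $\nabla\Psi(U^i_t)$ has moments of all orders. The processes $\tilde Y^i=Y^i-\e U^i$ and $\tilde X^i=\tilde Y^i+D'^i$ are absolutely continuous, and $\dot{\tilde Y}^i=b(t,Y^i)+\e^{-1}\nabla\Psi(U^i)$. For $j\ne i$, the point $Y^j_t$ is independent of $(Y^i,U^i)$ and has a bounded density. Hence for all $p\ge1$ and $r>0$,
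\begin{equation}\label{speed}
\E\big[1_{\{|Y^i_t-Y^j_t|\le r\e\}}|\e\dot{\tilde Y}^i_t|^p\big]\le C_{p,\eta}\,r^d\e^d.
\end{equation}

\textbf{Step 2: Links and colors.} Let $k$ be a large integer, chosen in Step 5 and depending only on $d$ and $q$. Define $r_l=10^{l-1}(1+4\eta)\e$ for $1\le l\le2k$, and $\bar r=10r_{2k}$. A pair becomes \emph{linked} when $|\tilde X^i-\tilde X^j|\le\bar r$, and it stays linked until this distance reaches $2\bar r$. A \emph{cluster} is a connected component of the graph of links. Let $\varsigma$ be the first time at which a cluster has more than $k$ particles.

Before $\varsigma$, give each new link the smallest color $l\in\{1,\ldots,2k\}$ not carried by a link sharing a particle with it. Simultaneous links are treated in lexicographic order. A link keeps its color while it lasts.

\textbf{Step 3: Projections.} Let $\zeta_{ij}$ be i.i.d.\ uniform on $B_1$, $\F_0$-measurable, and independent of everything so far. For a link $i<j$ of color $l$, set $\xi=\eta r_l\zeta_{ij}$ and
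\[
\pi(z)=\begin{cases}\xi+r_l(z-\xi)/|z-\xi|&\text{if }|z-\xi|<r_l,\\ z&\text{otherwise.}\end{cases}
\]
The \emph{push} of this link replaces $x_i$ by $x_j+\pi(x_i-x_j)$. It moves $x_i$ by at most $r_l$, and it leaves the pair at distance at least $(1-\eta)r_l$. It does nothing if $|x_i-x_j|\ge(1+\eta)r_l$.

For $t<\varsigma$, let $\Gamma_t$ be obtained from $\tilde X_t$ by applying the pushes of all links, in decreasing order of color. Colors below $l$ move any particle by at most $r_l/9$ in total. Thus a link of color $l\ge2$ ends at distance at least $r_l/2$, and a link of color $1$ ends at distance at least $(1-\eta)r_1$. A pair with $|\tilde X^i-\tilde X^j|\ge\bar r$ stays at distance at least $7r_{2k}$ at every stage. Consequently
\begin{equation}\label{sep}
|\Gamma^i_t-\Gamma^j_t|\ge(1+2\eta)\e\quad\text{for all }i\ne j.
\end{equation}
It also follows that a push is inactive when its link is created after time $0$ or removed.

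The input of the push of $\{i,j\}$ depends only on $\tilde X$ and on the variables $\zeta$ of higher colors. A rectifiable curve is Lebesgue null in $\R^d$, so by induction this input a.s.\ never hits $\xi$. Hence $\Gamma$ is absolutely continuous.

A push multiplies the largest speed in its cluster by at most $3(1+r_l/|z-\xi|)$. Because $q<d$, the $q$th moment of this factor with respect to $\zeta_{ij}$ is at most $C_\eta$, uniformly in $z$. Integrate out the variables $\zeta$, starting from the last push. For a particle $i$ in a cluster $\mathcal C$ this gives
\begin{equation}\label{push}
\E_\zeta|\dot\Gamma^i_t-\dot{\tilde X}^i_t|^q\le C_{\eta,k}\sum_{j\in\mathcal C}|\dot{\tilde X}^j_t|^q,
\end{equation}
where $\E_\zeta$ averages over the variables $\zeta$ alone.

For $t<\varsigma$ define $D''=\min(1,2t/\tau_n)(\Gamma-\tilde X)$ and $X=X'+D''$. For $t\ge\tau_n/2$ we have $X=\Gamma+\e U$, so \eqref{sep} gives $|X^i-X^j|\ge\e$.

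\textbf{Step 4: The cost of the projections.} Let $I^{ij}_t$ be the event that $\{i,j\}$ is linked at time $t$ and that, during the life of this link so far, $i$ or $j$ has been linked to a third particle. A link outside this event has color $1$ and forms a whole cluster. Its push is active only on $N^{ij}_t$. By \eqref{push},
\begin{equation}\label{repair}
\frac1n\sum_i\E\int_0^{T\wedge\varsigma}|\dot\Gamma^i_t-\dot{\tilde X}^i_t|^qdt\le\frac{C_{\eta,k}\,\kappa_n}{n^2\e^d}\sum_{i\ne j}\E\int_0^T\big(1_{N^{ij}_t}+1_{I^{ij}_t}\big)|\e\dot{\tilde X}^i_t|^qdt.
\end{equation}

Consider first $N^{ij}_t$. The part of $\dot{\tilde X}^i$ due to $\dot D'^i$ is bounded by \eqref{near}. On $N^{ij}_t$ we have $|Y^i_t-Y^j_t|\le3S^2\e$. Apply H\"older's inequality with $\theta=\nu/(8d)$, together with \eqref{near} and \eqref{speed} for $p=q/\theta$. The part due to $\dot{\tilde Y}^i$ is then asymptotically at most
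\[
CS^{-\nu(1-\theta)}S^{2d\theta}\le CS^{-\nu/2}.
\]

For $I^{ij}_t$, constants may depend on $S$. Linked particles satisfy $|Y^i-Y^j|\le C\e$. Outside an event whose probability is smaller than every power of $n$, no $Y^l$ moves more than $\e\log^2n$ in any time interval of length $\e^2\log n$. Let $t\ge\e^2\log n$, and distinguish two possibilities.
\begin{enumerate}
\item The link is older than $\e^2\log n$. Then $Y^i$ and $Y^j$ are within $C\e$ at both times $t$ and $t-\e^2\log n$. This has probability $O(\e^d(\log n)^{-d/2})$.
\item The link is younger. Then $Y^j_t$ and some third $Y^l_t$ lie within $C\e\log^2n$ of $Y^i_t$. This has probability $O(n\e^{2d}\log^{4d}n)$.
\end{enumerate}
Thus $\int_0^T\PP(I^{ij}_t)dt=o(\e^d)$. By the Cauchy-Schwarz inequality, \eqref{speed} and $|\e\dot D'|\le C$, these events contribute $o(1)$ to \eqref{repair}.

The derivative of the factor $\min(1,2t/\tau_n)$ costs at most $Cn\e^d\tau_n(\e/\tau_n)^q=O(\e^2)$, because $\tau_n\ge\e^2$. Altogether,
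\begin{equation}\label{small}
\limsup_{n\to\infty}\frac1n\sum_i\E\int_0^{T\wedge\varsigma}|\dot D''^i_t|^q\,dt\le CS^{-\nu/2},
\end{equation}
where $C$ does not depend on $S$.

\textbf{Step 5: Large clusters.} The same bound on oscillations, and a union bound over a time grid of mesh $\e^2$, give
\[
\PP(\varsigma\le T)\le C\e^{-2}n\,(n\e^d\log^{2d}n)^k+O(n^{-A})\quad\text{for every }A.
\]
This is smaller than any prescribed power of $n$ if $k$ is large.

If $\varsigma\ge\tau_n/2$, keep $X^i-\e U^i$ constant after $\varsigma$. By \eqref{sep} the constraint continues to hold. If $\varsigma<\tau_n/2$, move the points $X^i-\e U^i$ at constant speed during $[\varsigma,\varsigma+\tau_n/2]$ to fixed sites at mutual distance at least $2\e$, and keep them there. In both cases \eqref{constraint} holds. The $2q$th moments of these controls are bounded by a power of $n$ which depends only on $d$ and $q$. So for a suitable $k$ the Cauchy-Schwarz inequality shows that the time after $\varsigma$ contributes $o(1)$ to the cost.

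Before $\varsigma$, the total displacement $D=D'+D''$ is $O(\e)$, and $\dot D''^i=0$ unless $i$ is linked. Hence \eqref{split} applies. Combine it with \eqref{up1}, \eqref{small} and $\ell(a+a')\le(1+\eta)\ell(a)+C_\eta|a'|^q$. Letting $S\to\infty$ and then $\eta\to0$ completes the proof of Proposition \ref{pr:upper}. \hfill\qedsymbol

\section{Proofs of the limit theorems}\label{se:proofs}

\subsection*{Proof of Theorem \ref{th:main}}
Let $c=c_\kappa<\infty$. Proposition \ref{pr:upper} gives $\limsup V_n\le V(c)$. For a near-optimal sequence, $J_n$ is therefore bounded, and the laws of $\hm^n$ are tight. Along subsequences, Proposition \ref{pr:lower} gives
\[
V(c)\ge\limsup V_n\ge\liminf V_n\ge\E\,J^c(m,\alpha)\ge V(c).
\]
Thus $V_n\to V(c)$, and $J^c(m,\alpha)=V(c)$ a.s.

In the hard case with $\kappa=\infty$, decrease $\e_n$ so that $n\e_n^{d-q}=\kappa'$. This relaxes the constraint. Hence $\liminf V_n\ge V(\kappa'c_1)\ge V(0)+T\kappa'c_1/2$ for every $\kappa'<\infty$. \hfill\qedsymbol

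\subsection*{Proof of Theorem \ref{th:converse}}
For $m\in\M^*(c_\kappa)$, the controls of Proposition \ref{pr:upper} are near-optimal by Theorem \ref{th:main}, and the laws of $\hm^n$ converge to $\delta_m$. Choosing among finitely many such controls at random at time zero realizes any finite mixture of point masses. These mixtures are dense among the laws concentrated on $\M^*(c_\kappa)$. A diagonal argument finishes the proof. \hfill\qedsymbol

\subsection*{Proof of Theorem \ref{th:dist}}
The choice $D=0$ in \eqref{split} gives $\limsup V_n^{\rm dist}\le V(c_\infty)$, for any $\kappa$. Conversely, take distributed controls with bounded costs, and let $m^i_t$ be the law of $X^i_t$. Along a subsequence, $\bar m^n=\frac1n\sum_im^i$ converges to a flow $m$. By independence, $\hm^n\to m$ in probability. By Lemma \ref{le:local}, $m$ has a density.

Let $u^i_t$ be the minimum of the measures $m^i_t$ and $m^i_{t-r}*p_r$ for $t>r$, and let $u^i_t=0$ for $t\le r$. Then $u^i_t\le\|p_r\|_\infty$. Duhamel's formula gives
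\[
\|m^i_t-m^i_{t-r}*p_r\|_{\rm TV}\le C\int_{t-r}^t(t-s)^{-1/2}\,\E|\alpha^i_s|\,ds.
\]
So $\bar u^n=\frac1n\sum_iu^i$ is within $O(\sqrt r)$ of $\bar m^n_{t-r}*p_r$ in $L^1([r,T]\times\T^d)$. If $r=r_n\to0$ slowly enough, then $\bar u^n\to m$ in $L^1$ and $\|p_r\|^2_\infty=o(n)$. Independence yields
\[
\Pi_n\ge\frac12\int_0^T\!\!\int\bar u^n_t\,(w_n*\bar u^n_t)\,dx\,dt-o(1).
\]
By Fatou's lemma, $\liminf\Pi_n\ge\frac12c_\infty Q(m)$. Using this in place of Proposition \ref{pr:defect}, the proof of Proposition \ref{pr:lower} gives $\liminf V_n^{\rm dist}\ge V(c_\infty)$. The remaining claims follow from Theorem \ref{th:main}, Proposition \ref{pr:c} and $Q\ge T$. \hfill\qedsymbol

\begin{remark}\label{re:q}
Suppose that $q\ge d\ge2$, that $w$ is soft, and that $\e_n\ge n^{-A}$ for some $A$. Then Theorems \ref{th:main} and \ref{th:converse} hold with $c_\kappa$ replaced by $\int w$. Indeed, choose $q_0\in(1,d)$ with $n\e_n^{d-q_0}\to\infty$. Proposition \ref{pr:defect} applies with $|a|^{q_0}$ in place of $\ell$, and $L\ge|a|^{q_0}$ for large $a$. This gives the lower bound. The upper bound with $D=0$ does not use the condition $q<d$.
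\end{remark}

\end{document}
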